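\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\Cov}{\mathfrak{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\rp}[1]{\mathbf{#1}}
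\newcommand{\tf}{\widetilde{\mathbf{4}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}

\title{A Structure Theorem for Covers of Degree Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gorenstein covers of degree $3$, $4$ and $5$ are parametrized by tensors, by work of Miranda, Casnati--Ekedahl and Bhargava. No such description has been known in degree $6$. We attach a sextic cover to each family of $E_8$-bundles on the projective line that is equivariant for the icosahedral group and has invariant Euler characteristic zero. We prove that, over any base in characteristic zero, every Gorenstein sextic cover with fibers of embedding dimension at most three comes from exactly one such family. This includes all sextic covers between smooth varieties. It omits a single Gorenstein algebra, which no smooth parameter space can accommodate.
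\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

We begin with the objects to be classified. All schemes are over $\CC$, except in Remark \ref{rmk: Q}.

\begin{defn}
A \emph{cover of degree $d$} of a scheme $Z$ is a commutative $\OO_Z$-algebra $\R$ which is locally free of rank $d$, or equivalently the morphism $\Spec\R\to Z$. Its \emph{Tschirnhausen bundle} is the kernel $\E$ of the trace $\R\to\OO_Z$, and its \emph{discriminant} is the zero scheme of the determinant of the trace form. The cover is \emph{Gorenstein} if its fibers are. We write $\Cov_d$ for the stack of covers of degree $d$.
\end{defn}

The structure constants of a cover are bound by the equations of associativity. A structure theorem replaces them by data that can be deformed freely. For cubic rings this was done by Delone and Faddeev \cite{DF}, and for triple covers of varieties by Miranda \cite{Mir}. Casnati and Ekedahl \cite{CE} and Casnati \cite{Cas2} treated Gorenstein covers of degree $4$ and $5$. On the arithmetic side, Wright and Yukie \cite{WY} parametrized \'etale algebras of these degrees over a field, and Bhargava \cite{Bha3,Bha4} parametrized quartic and quintic rings. The following form of the geometric results, valid over any base, can be found in \cite{LVW}; see also \cite{Wood}.

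\begin{thm}[\cite{Mir,CE,Cas2,LVW}]\label{thm: low degree}
For $d=3,4,5$, the stack of Gorenstein covers of degree $d$ is an open substack of a quotient $[W_d/G_d]$, where $G_d$ is a reductive group acting linearly on
\[
W_3=\Sym^3\CC^2,\qquad W_4=\CC^2\otimes\Sym^2\CC^3,\qquad W_5=\CC^4\otimes\wedge^2\CC^5 .
\]
\end{thm}

These representations come from gradings of the Lie algebras $G_2$, $F_4$ and $E_8$. Each has an open orbit with stabilizer $S_d$, and the series stops at $d=5$. This leaves the following well-known question.

\begin{prob}\label{prob}
Find a structure theorem for covers of degree six.
\end{prob}

Some partial answers are available. A Gorenstein sextic cover has a relative canonical embedding of codimension four, whose resolution is described in \cite{CE}, but the maps in that resolution satisfy nonlinear equations. Casnati \cite{Cas4} studied a special class of sextic covers given by a determinantal construction. Recently Frengley and Vemulapalli \cite{FV} determined which bundles occur as Tschirnhausen bundles of sextic covers of $\PP^1$.

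Our answer to Problem \ref{prob} uses bundles with structure group $E_8$ in place of tensors. Let $\g$ be the simple Lie algebra of type $E_8$, let $Y=\PP^1$, and let $\Gamma\subset\PGL_2(\CC)$ be the icosahedral group, so that $\Gamma\simeq\Alt_5$. For a $\Gamma$-equivariant vector bundle $V$ on $Y$, put $h^i_\Gamma(V)=\dim H^i(Y,V)^\Gamma$.

\begin{defn}\label{def: icosahedral}
An \emph{icosahedral bundle} over $Z$ is a $\Gamma$-equivariant bundle of Lie algebras $\V$ on $Y\times Z$, \'etale locally isomorphic to $\g\otimes\OO$, such that $h^0_\Gamma(\V_z)=h^1_\Gamma(\V_z)$ for all geometric points $z$ of $Z$. We write $\BB$ for the stack of icosahedral bundles.
\end{defn}

Bundles on a curve are unobstructed, so $\BB$ is smooth. If $p\colon Y\times Z\to Z$ is the projection, then $(Rp_*\V)^\Gamma$ is locally a map between two free modules of equal rank. Its determinant defines a closed subscheme $\Theta(\V)\subset Z$.

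Let $\Cov_6^\circ\subset\Cov_6$ be the open substack of Gorenstein covers whose fibers have embedding dimension at most three at every point.

\begin{thm}\label{thm: main}
There is a morphism $\Phi\colon\BB\to\Cov_6$ such that the discriminant of $\Phi(\V)$ is $\Theta(\V)$, and such that
\[
\Phi\colon\Phi^{-1}(\Cov_6^\circ)\longrightarrow\Cov_6^\circ
\]
is an isomorphism. In other words, over any scheme $Z$, each cover in $\Cov_6^\circ(Z)$ comes from an icosahedral bundle over $Z$, which is unique up to a unique isomorphism compatible with the cover.

The open substack $\Phi^{-1}(\Cov_6^\circ)$ consists of the generizations of the two bundles $V^{(1)}$ and $V^{(2)}$ given by \eqref{eqn: two bundles}.
\end{thm}

The projectivized Tschirnhausen bundle of $\Phi(\V)$ is read off from the restriction of $\V$ to a vertex of the icosahedron; see Proposition \ref{prop: flat}.

\begin{rmk}\label{rmk: sharp}
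Exactly one Gorenstein algebra of length six lies outside $\Cov_6^\circ$, namely the local algebra with Hilbert function $(1,4,1)$. It is a singular point of $\Cov_6$ \cite{CN}. So $\Cov_6^\circ$ is the largest open substack of Gorenstein sextic covers that can be identified with an open part of a smooth stack, and the restriction on the embedding dimension cannot be removed. We do not determine the fibers of $\Phi$ outside $\Cov_6^\circ$.
\end{rmk}

A finite surjective morphism of smooth varieties is flat, and its fibers are local complete intersections. An Artinian complete intersection of embedding dimension $r$ has length at least $2^r$. Hence Theorem \ref{thm: main} applies to all such morphisms of degree six.

\begin{cor}
Every finite morphism $X\to Z$ of degree six between smooth varieties is the cover attached to a unique icosahedral bundle over $Z$.
\end{cor}

Twisting the monodromy by an outer automorphism of $S_6$ turns an \'etale sextic cover into another one, which we call its \emph{twin}. The construction of $\Phi$ treats a cover and its twin together, and this gives a second consequence.

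\begin{cor}\label{cor: twin}
The passage to the twin extends to a morphism $\Cov_6^\circ\to\Cov_6$. Thus every cover in $\Cov_6^\circ$ has a flat twin cover of degree six, whose formation commutes with base change.
\end{cor}

The symmetric group enters through a finite subgroup $\Alt_5\times S_6$ of $E_8(\CC)$ found by Borovik \cite{Bor}, and through Lusztig's conjugacy theorem \cite{Lus} for its first factor. Together they show that $\BB$ has a dense point with automorphism group $S_6$. This point plays the part of the open orbit in Theorem \ref{thm: low degree}. Stacks of bundles with an open point of finite stabilizer are familiar from the theory of rigid automorphic forms \cite{Yun}.

Section \ref{sec: preliminaries} collects the group theory and constructs linear charts of $\BB$. In \S\ref{sec: extension} we describe the divisor $\Theta$ and define $\Phi$. Section \ref{sec: proof} compares two charts of $\BB$ with two miniversal deformations, and deduces Theorem \ref{thm: main}.

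\section{Preliminaries}\label{sec: preliminaries}

Put $G=\Aut(\g)$. This group is connected, simply connected and adjoint, so a bundle of Lie algebras with fiber $\g$ is the same as a principal $G$-bundle. Thus $\BB$ is open and closed in the algebraic stack of $G$-bundles on $[Y/\Gamma]$. We identify roots with coroots by the invariant form for which roots have norm $2$. Then
\begin{equation}\label{eqn: killing}
\sum_{\alpha}(\alpha,\lambda)^2=60\,(\lambda,\lambda)
\end{equation}
for every cocharacter $\lambda$, where $\alpha$ runs over the roots.

A homomorphism $\Gamma\to G$ is called \emph{regular} if its centralizer is finite, or equivalently if $\g^\Gamma=0$.

\begin{thm}\label{thm: group}
\leavevmode
\begin{enumerate}
\item \textup{(Frey \cite{Frey}, Lusztig \cite[0.1, 1.10, 4.5]{Lus})} There is a regular homomorphism $\rho\colon\Gamma\to G$, and it is unique up to conjugation. If $\gamma\in\Gamma$ has order $2$, $3$ or $5$, the centralizer of $\rho(\gamma)$ is semisimple of type $D_8$, $A_8$ or $A_4A_4$, respectively.
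\item \textup{(Borovik \cite{Bor}; see also \cite{CG,LS})} The centralizer $S$ of $\rho(\Gamma)$ is isomorphic to $S_6$. The normalizer of $\rho(\Gamma)$ has the form $(\Alt_5\times S_6).2$, and it lies in no proper closed subgroup of positive dimension.
\end{enumerate}
\end{thm}

We record two consequences. First, $\g^S=0$, because the normalizer of $\rho(\Gamma)$ normalizes the identity component of the centralizer of $S$. Second, by the uniqueness in (1), some $\nu\in G$ normalizes $\rho(\Gamma)$ and induces an outer automorphism on it. This $\nu$ also normalizes $S$.

Let $V_\rho=\g\otimes\OO_Y$, with $\Gamma$ acting on $\g$ through $\rho$. It is a point of $\BB$ with automorphism group $S$.

\begin{lem}\label{lem: grading}
Every $V\in\BB(\CC)$ has a $\Gamma$-stable Lie algebra grading $V=\bigoplus_{n}V_n$ in which $V_n$ is a direct sum of copies of $\OO(n)$. It is the eigenspace decomposition of $\ad\eta$ for some $\eta\in H^0(Y,V)^\Gamma$. If $h^0_\Gamma(V)=0$, then $V\simeq V_\rho$.
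\end{lem}

\begin{proof}
Consider the sections $\eta\in H^0(Y,V)$ such that, for every $n$, the operator $\ad\eta$ is the scalar $n$ on the Harder--Narasimhan quotient of slope $n$. Such sections exist, since every $G$-bundle on $\PP^1$ is induced from $\OO(1)$ by a cocharacter \cite{Gro}. They form a $\Gamma$-stable affine space, so averaging gives an invariant one. Its eigenbundles give the grading. If $h^0_\Gamma(V)=0$, then $\eta=0$ and $V$ is a trivial bundle. In that case $\Gamma$ acts through a regular homomorphism, and Theorem \ref{thm: group} applies.
\end{proof}

The grading defines an action $\lambda\colon\Gm\to\Aut(V)$, which is a cocharacter of $G$ on each fiber. Let $\Theta\subset\BB$ be the closed substack given by the schemes $\Theta(\V)$. Its complement is the locus $h^0_\Gamma=0$. By Lemma \ref{lem: grading}, this complement is the classifying stack $BS$.

We call an icosahedral bundle $\V$ over a smooth variety $Z$ \emph{complete} if the Kodaira--Spencer map $T_zZ\to H^1(Y,\V_z)^\Gamma$ is surjective for all $z$. This means that $Z\to\BB$ is smooth.

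\begin{lem}\label{lem: chart}
Let $V\in\BB(\CC)$, and let $T$ be a torus acting on $V$ through which $\lambda$ factors. Put $N=H^1(Y,V)^\Gamma$. There is a complete $T$-equivariant icosahedral bundle $\V$ over $N$ with $\V_0=V$, whose Kodaira--Spencer map at $0$ is the identity. Moreover, $Y$ is covered by two $\Gamma$-stable open sets $Y_i$ such that $\V|_{Y_i\times N}$ is the pull-back of $V|_{Y_i}$, equivariantly for $\Gamma\times T$.
\end{lem}

\begin{proof}
Let $Y_1$ and $Y_2$ be the complements of two distinct $\Gamma$-orbits. Only the $V_n$ with $n\le-2$ contribute to $N$. So we can choose \v{C}ech representatives by a $T$-equivariant linear map
\[
c\colon N\longrightarrow H^0\Big(Y_1\cap Y_2,\bigoplus_{n\le-2}V_n\Big)^\Gamma .
\]
The operators $\ad c(z)$ are nilpotent. Glue the pull-backs of $V|_{Y_1}$ and $V|_{Y_2}$ by $\exp(\ad c(z))$. The Kodaira--Spencer map at $0$ is then the identity. The locus where it is surjective is open and $T$-stable, and it contains $0$. It is all of $N$, since the closure of every $\lambda$-orbit contains $0$.
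\end{proof}

We call $N$, with this family, the \emph{chart} at $V$. The ring $\CC[N]$ is graded by the characters of $T$. It has one coordinate of degree $w$ for each weight $-w$ of $N$, and all coordinates have positive degree for $\lambda$. The scheme $\Theta(\V)$ is cut out by the canonical section of the inverse determinant of $(Rp_*\V)^\Gamma$. This section is $T$-invariant, so it is given by a homogeneous polynomial $\delta\in\CC[N]$ with
\begin{equation}\label{eqn: degree}
\deg\delta=\sum\big(\text{weights of }H^0(Y,V)^\Gamma\big)-\sum\big(\text{weights of }H^1(Y,V)^\Gamma\big).
\end{equation}

\begin{lem}\label{lem: generic}
Let $\V$ be complete over $Z$, and let $Z'\subset Z$ be an irreducible closed subvariety of codimension $k$. At a general point $z\in Z'$, the Kodaira--Spencer map vanishes on $T_zZ'$, and $h^1_\Gamma(\V_z)\le k$.
\end{lem}

\begin{proof}
Over the algebraic closure of $\CC(Z')$, the underlying $G$-bundle is induced from $\OO(1)$ by a cocharacter. Hence the family of underlying $G$-bundles becomes constant on a variety \'etale over $Z'$. Its Kodaira--Spencer map is the composition of ours with the inclusion $H^1(Y,\V_z)^\Gamma\subset H^1(Y,\V_z)$. This gives the first assertion, and the second follows from completeness.
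\end{proof}

The case $k=0$ shows that $BS$ is dense in $\BB$. So $\delta\neq0$ on every chart, and $\Theta$ is a Cartier divisor. The case $k=1$ shows that $h^0_\Gamma=h^1_\Gamma=1$ at a general point of each component of $\Theta$.

Finally, the conjugacy class of an automorphism of finite order is constant in a connected family. So if $\gamma\in\Gamma$ fixes $y\in Y$, then for every $V\in\BB(\CC)$ it acts on the fiber $V_y$ as a conjugate of $\rho(\gamma)$.

\section{The extension of the sextic cover}\label{sec: extension}

Over $BS$, an icosahedral bundle is the same as an $S$-torsor, and so it gives an \'etale cover of degree six. The goal of this section is Proposition \ref{prop: flat}, which extends this cover to a flat one over $\BB$. We use that $\Theta$ is not empty. This follows from Lemma \ref{lem: cohomology}, whose proof is a direct computation independent of the present section.

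\begin{lem}\label{lem: root}
Let $V\in\BB(\CC)$ satisfy $h^1_\Gamma(V)=1$, and take $T=\Gm$ acting by $\lambda$. Then $\lambda$ is a root. The chart at $V$ is a line whose coordinate $t$ has degree $2$, and $\delta$ is a nonzero multiple of $t$.
\end{lem}

\begin{proof}
The space $H^0(Y,V)^\Gamma$ is spanned by $\eta$, which has weight $0$. Let $n\ge2$ be the degree of $t$. By \eqref{eqn: degree}, $\delta$ has degree $n$ too, so it is a multiple of $t$. Write $\chi_\Gamma=h^0_\Gamma-h^1_\Gamma$. The holomorphic Lefschetz formula gives
\[
n=\sum_m m\,\chi_\Gamma(V_m)=\frac1{60}\Big(\sum_m m(m+1)\rk V_m+\sum_{\gamma\ne1}\sum_{y\in Y^\gamma}\frac{\tr(\gamma\circ\ad\eta(y))}{1-\zeta_{\gamma,y}}\Big),
\]
where $\zeta_{\gamma,y}$ is the eigenvalue of $\gamma$ on the cotangent line at $y$. The element $\eta(y)$ lies in the fixed subalgebra $V_y^\gamma$, which is semisimple by Theorem \ref{thm: group}. The linear form $x\mapsto\tr(\gamma\circ\ad x)$ on $V_y^\gamma$ kills commutators, so it is zero. Since $\rk V_m=\rk V_{-m}$, formula \eqref{eqn: killing} now gives $n=(\lambda,\lambda)$.

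On the other hand $V_{-n}\ne0$, so $n=(\alpha,\lambda)$ for some root $\alpha$. By the Cauchy--Schwarz inequality, $n^2\le2n$. Hence $n=(\lambda,\lambda)=2$.
\end{proof}

In particular $\Theta$ is generically reduced. As a Cartier divisor on a smooth stack, it is reduced.

Let $\rp3=H^0(Y,T_Y)$, and let $\rp3'$ be the other irreducible representation of $\Gamma$ of dimension three. If $\sigma\in S$ is an involution such that $\g^\sigma$ has type $A_1E_7$, let $\fa_\sigma\subset\g^\sigma$ be the ideal of type $A_1$. It is stable under $\Gamma$. Let $\mathcal T\subset S$ be the set of such involutions with $\fa_\sigma\simeq\rp3$.

\begin{lem}\label{lem: divisor}
There is an isomorphism $S\simeq S_6$ under which $\mathcal T$ is the set of transpositions. Up to isomorphism, there is exactly one $V\in\BB(\CC)$ with $h^1_\Gamma(V)=1$. On its chart, the $S$-torsor over $\{t\ne0\}$ has monodromy $\sigma\in\mathcal T$, and every element of the centralizer $C_S(\sigma)$ extends to an automorphism of the family over the whole chart.
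\end{lem}

\begin{proof}
Take any $V$ as in Lemma \ref{lem: root}, let $\V$ be the family on its chart, and identify the fiber at $t=1$ with $V_\rho$. The element $-1\in\Gm$ acts trivially on the chart, so it acts on $V_\rho$ by some $\sigma\in S$. This $\sigma$ is the monodromy. It is conjugate in $G$ to $\lambda(-1)$, so $\g^\sigma$ has type $A_1E_7$.

Restrict the local sections of $\V$ of degree $m$ to $t=1$. This gives a $\Gamma$-stable subbundle $F_m\subset\g\otimes\OO_Y$, and $\V$ corresponds to the graded $\OO_Y[t]$-module $\bigoplus_m F_m\,t^{m/2}$. In the descriptions of Lemma \ref{lem: chart} over $Y_1$ and $Y_2$, we have
\[
F_m=V_m\oplus V_{m-2}\oplus\cdots,\qquad \fa_\sigma\otimes\OO=V_{-2}\oplus\OO\eta\oplus V_2 .
\]
Since $\lambda$ is a root, $V_m=0$ for $|m|>2$, the bundles $V_{\pm2}$ have rank one, and $[V_{-2},V_1]=V_{-1}$. It follows that $F_m=0$ for $m<-2$, that $F_m$ is the $(-1)^m$-eigenbundle of $\sigma$ for $m\ge1$, and that
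\[
F_{-1}=[F_{-2},F_1],\qquad F_0=F_2\cap F_{-2}^{\perp},
\]
where $\perp$ refers to the Killing form.

The line bundle $F_{-2}$ has degree $-2$. As $\Gamma$ is perfect, it is equivariantly isomorphic to the dual of $T_Y$. Its inclusion in $\fa_\sigma\otimes\OO_Y$ is therefore a nonzero element of $(\fa_\sigma\otimes\rp3)^\Gamma$. So $\fa_\sigma\simeq\rp3$, that is, $\sigma\in\mathcal T$. By Schur's lemma, $F_{-2}$ is determined by $\sigma$. Hence all the $F_m$ are determined by $\sigma$, and they are preserved by $C_S(\sigma)$.

It remains to identify $\mathcal T$, which is a nonempty union of conjugacy classes. The element $\nu$ exchanges $\rp3$ and $\rp3'$, so $\mathcal T$ and $\nu\mathcal T\nu^{-1}$ are disjoint. The classes of involutions in $S_6$ have $15$, $15$ and $45$ elements, and every automorphism preserves the last class. So $\mathcal T$ is one of the classes with $15$ elements. These two are exchanged by an outer automorphism, which gives the first assertion. Since $\mathcal T$ is a single class, $V$ is unique.
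\end{proof}

We fix such an isomorphism $S\simeq S_6$, and we call the chart of Lemma \ref{lem: divisor} the \emph{standard line}. Its image in $\BB$ is open. By Lemma \ref{lem: generic}, the complement of this image has codimension at least two.

\begin{lem}\label{lem: rigidity}
Let $\V$ and $\V'$ be icosahedral bundles over a smooth variety $Z$ such that $\Theta(\V)=\Theta(\V')$ is a reduced divisor. Then every isomorphism $\V\simeq\V'$ over the complement of this divisor extends uniquely to $Z$.
\end{lem}

\begin{proof}
Uniqueness is clear. By Hartogs' theorem on $Y\times Z$, it is enough to extend the isomorphism and its inverse at the generic point of each component $D$ of the divisor. We may check this after passing from the local ring of $D$ to $k[[t]]$, where $t$ is a uniformizer and $k$ is the algebraic closure of $\CC(D)$.

The divisor is reduced, so $h^1_\Gamma=1$ at a general point of $D$, for both families. The standard line is smooth over $\BB$. Hence over $k[[t]]$ both families are pulled back from it, by maps that send its coordinate to uniformizers. Every unit of $k[[t]]$ is a square, so by $\Gm$-equivariance we may take both uniformizers to be $t$. The given isomorphism is then an automorphism of the $S$-torsor over $k((t))$ with monodromy $\sigma$. It is thus given by an element of $C_S(\sigma)$, and it extends by Lemma \ref{lem: divisor}.
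\end{proof}

Fix $\gamma\in\Gamma$ of order five and a point $y\in Y$ fixed by it. Let $K$ be the centralizer of $\rho(\gamma)$ in $G$. It is connected because $G$ is simply connected. It has type $A_4A_4$, and $\pi_1(K)\simeq\ZZ/5$ since its root lattice has index five in that of $E_8$. Each simple factor gives two surjections $K\to\PGL_5$ up to conjugation, which are dual to each other. We call these four homomorphisms the \emph{projections} of $K$.

For an icosahedral bundle $\V$ over $Z$, the isomorphisms of $(\g,\rho(\gamma))$ with $(\V|_{y\times Z},\gamma)$ form a $K$-torsor on $Z$. So each projection $\pi$ defines a $\PP^4$-bundle $\mathcal P_\pi$ on $\BB$.

Let $\R$ be the integral closure of $\OO_\BB$ in the \'etale algebra on $BS$ given by the natural action of $S_6$ on six letters. Let $\R'$ be the integral closure in its twin. These sheaves are well defined on $\BB$, since normalization commutes with smooth base change. Let $\E\subset\R$ and $\E'\subset\R'$ be the kernels of the traces. They are reflexive of rank five.

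\begin{prop}\label{prop: flat}
The algebras $\R$ and $\R'$ are locally free of rank six, and the discriminant of $\R$ is $\Theta$. There is a projection $\pi_0$ such that the bundle of lines $\PP(\E)$ is isomorphic to $\mathcal P_{\pi_0}$. Moreover, the four projections induce four different isomorphisms $\pi_1(K)\to\pi_1(\PGL_5)$.
\end{prop}

\begin{proof}
Let $V$ be the central fiber of the standard line, and view $\lambda$ as a cocharacter of $K$. Its root space is the fiber at $y$ of $V_2\simeq T_Y$, on which $\gamma$ acts nontrivially. So $\lambda$ is not a root of $K$, and it pairs with the roots of $K$ to $0$ or $\pm1$. Its components in the two factors are therefore zero or minuscule, and they have norm $0$, $4/5$ or $6/5$. The norms add up to $2$. Hence, up to order and a common shift, the weights of $\pi\circ\lambda$ for the four projections $\pi$ are
\begin{equation}\label{eqn: four}
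\pm(0,0,0,0,1),\qquad\pm(0,0,1,1,1).
\end{equation}
Their sums are the four nonzero classes modulo $5$, which proves the last assertion. Let $\pi_0$ and $\pi_0'$ be the projections that give $(0,0,0,0,1)$ and $(0,0,1,1,1)$.

The restrictions of $\pi_0$ and $\pi_0'$ to $S$ lift to linear representations, because the Schur multiplier of $S_6$ has order two and the dimension is odd. These representations are irreducible since $\g^S=0$. By \eqref{eqn: four}, a transposition has trace $\pm3$ in the first and $\pm1$ in the second. Up to the sign character, they are thus the standard representation and its twist by an outer automorphism. So over $BS$ we have isomorphisms
\begin{equation}\label{eqn: projective}
\PP(\E)\simeq\mathcal P_{\pi_0},\qquad\PP(\E')\simeq\mathcal P_{\pi_0'} .
\end{equation}

On the standard line, $\R=\CC[t]^4\times\CC[t^{1/2}]$ and $\R'=\CC[t^{1/2}]^3$. So $\E$ and $\E'$ are graded free modules with generators of degrees $(0,0,0,0,1)$ and $(0,0,1,1,1)$. By Lemma \ref{lem: chart}, $\mathcal P_{\pi_0}=\PP(\mathcal W)$ for a graded free module $\mathcal W$ with generators of the same degrees as $\E$. The first isomorphism in \eqref{eqn: projective} is $\Gm$-equivariant, so it is determined by its value at $t=1$. Lift that value to a linear map. The lift commutes with $-1\in\Gm$ up to sign, and the sign is $+$ because the two eigenspaces have different dimensions. Both $\E$ and $\mathcal W$ are freely generated by the $(+1)$-eigenspace in degree $0$ and the $(-1)$-eigenspace in degree $1$. So the lift extends to a graded isomorphism $\E\simeq\mathcal W$. The same argument applies to $\E'$.

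Thus the isomorphisms \eqref{eqn: projective} extend outside a closed substack of codimension at least two. Work on a smooth variety which is smooth over $\BB$, and localize in the \'etale topology so that $\mathcal P_{\pi_0}$ is trivial. Outside codimension two we then have $\E\simeq\mathcal L^{\oplus5}$ for a line bundle $\mathcal L$. The line bundle extends, and by reflexivity so does the isomorphism. Hence $\E$ is locally free and $\PP(\E)\simeq\mathcal P_{\pi_0}$ on all of $\BB$. In the same way $\E'$ is locally free.

Finally, the discriminant of $\R$ and $\Theta$ are Cartier divisors that agree on the standard line. So they are equal.
\end{proof}

We define $\Phi\colon\BB\to\Cov_6$ to be the morphism given by $\R$.

\section{Proof of Theorem \ref{thm: main}}\label{sec: proof}

We shall see that all of $\Cov_6^\circ$ is reached by deforming the two algebras
\[
\Lambda_1=\CC[x,y]/(x^2,y^3),\qquad\Lambda_2=\CC[x,y,z]/(xy,\,xz,\,y^2,\,z^2,\,x^3+yz).
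\]
We write down a bundle over each of them, and then show that its chart is the miniversal deformation.

\subsection*{Two bundles}
The irreducible representations of the binary icosahedral group are $\rp1,\rp2,\rp2',\rp3,\rp3',\rp4,\tf,\rp5,\rp6$, where $\rp2=H^0(Y,\OO(1))$ and $\tf=\Sym^3\rp2$. They are all self-dual. For $n\le5$ the representation $\Sym^n\rp2$ is $\rp1,\rp2,\rp3,\tf,\rp5,\rp6$, and the further values that we need are as follows.
\[
\begin{array}{c|cccccc}
n&6&7&8&9&10&12\\ \hline
\Sym^n\rp2&\rp3'+\rp4&\rp2'+\rp6&\rp4+\rp5&\tf+\rp6&\rp3+\rp3'+\rp5&\rp1+\rp3+\rp4+\rp5
\end{array}
\]

There is a homomorphism $\SL_3^4\to G$ with finite kernel. If $M_1,\dots,M_4$ are the standard representations of the factors, then $\g=\bigoplus_i\mathfrak{sl}(M_i)\oplus J\oplus J^*$, where
\[
J=(M_1\otimes M_2\otimes M_3)\oplus(M_1\otimes M_2^*\otimes M_4)\oplus(M_1^*\otimes M_3\otimes M_4)\oplus(M_2^*\otimes M_3\otimes M_4^*).
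\]
For odd $k$, the bundle $U_k=(\rp2'\otimes\OO(k))\oplus\OO(-2k)$ is $\Gamma$-equivariant and has trivial determinant. Define $V^{(1)}$ and $V^{(2)}$ by substituting the following bundles for $(M_1,M_2,M_3,M_4)$:
\begin{equation}\label{eqn: two bundles}
V^{(1)}\colon\ (\rp3'\otimes\OO,\ \rp3'\otimes\OO,\ U_1,\ U_3),\qquad
V^{(2)}\colon\ (\rp3\otimes\OO,\ \rp3\otimes\OO,\ U_3,\ U_3).
\end{equation}
Let $T=\Gm^2$ act on them as follows. The first factor acts on the two summands of $M_3$ with weights $1$ and $-2$, and the second factor acts on $M_4$ in the same way.

\begin{lem}\label{lem: cohomology}
The bundles $V^{(1)}$ and $V^{(2)}$ lie in $\BB$, and $\lambda$ factors through $T$. The coordinates of their charts $N_1$ and $N_2$ have the degrees
\begin{align*}
N_1\colon\quad&(2,0),\ (2,1),\ (2,2),\ (0,2),\ (0,3),\ (-1,1),\ (-1,2),\\
N_2\colon\quad&(1,1),\ (2,2),\ (2,0),\ (0,2),\ (2,1),\ (1,2),\ (3,0),\ (0,3).
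\end{align*}
The polynomial $\delta$ has degree $(6,18)$ on $N_1$ and $(18,18)$ on $N_2$.
\end{lem}

\begin{proof}
The part of weight $w=(u,v)$ has the form $\g_w\otimes\OO(n)$, where $n=u+3v$ for $V^{(1)}$ and $n=3u+3v$ for $V^{(2)}$. These linear forms give $\lambda$. The representation $\g_w$ depends only on the unordered pair $\{|u|,|v|\}$, and the decomposition of $\g$ yields the following table for $w\neq0$.
\[
\begin{array}{ccc}
\toprule
\{|u|,|v|\}&V^{(1)}&V^{(2)}\\
\midrule
\{1,0\}&2\cdot\rp2'+2\cdot\tf+\rp6&\rp2'+\tf+2\cdot\rp6\\
\{2,0\}&\rp1+\rp3'+\rp5&\rp1+\rp3+\rp5\\
\{3,0\}&\rp2'&\rp2'\\
\{1,1\}&\rp1+2\cdot\rp3'+\rp5&\rp3+\rp4+\rp5\\
\{2,1\}&\rp2'+\tf&\rp6\\
\{2,2\}&\rp3'&\rp3\\
\bottomrule
\end{array}
\]
In both cases $\g_0$ has a two-dimensional space of invariants.

For $n\ge0$, the multiplicity of $w$ in $H^0(Y,V^{(i)})^\Gamma$ is the dimension of the space of equivariant maps $\Sym^n\rp2\to\g_w$. For $n\ge2$, the multiplicity of $-w$ in $H^1(Y,V^{(i)})^\Gamma$ is obtained in the same way from $\Sym^{n-2}\rp2$. The second rule gives the two lists in the statement. The first rule gives the weights
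\begin{align*}
H^0(Y,V^{(1)})^\Gamma\colon\quad&0,\ 0,\ (0,1),\ (0,1),\ (0,2),\ (1,1),\ (1,2),\\
H^0(Y,V^{(2)})^\Gamma\colon\quad&0,\ 0,\ (1,0),\ (0,1),\ (1,1),\ (2,1),\ (1,2),\ (2,2).
\end{align*}
So $h^0_\Gamma=h^1_\Gamma$ in both cases. The degrees of $\delta$ follow from \eqref{eqn: degree}.
\end{proof}

Let $R_i$ be the ring of sections of $\R$ on $N_i$. It is a normal ring, and a graded free module of rank six over $\CC[N_i]$.

\begin{lem}\label{lem: basis}
The module $R_i$ has a homogeneous basis consisting of $1$ and five elements of the degrees
\begin{align*}
R_1\colon\quad&(0,1),\ (0,2),\ (1,1),\ (1,2),\ (1,3),\\
R_2\colon\quad&(1,1),\ (2,1),\ (1,2),\ (2,2),\ (3,3).
\end{align*}
\end{lem}

\begin{proof}
We have to find the weights of $T$ on the fiber of $\E$ at $0$. Their sum is half the degree of the discriminant. By Lemma \ref{lem: cohomology} it is $(3,9)$ for $i=1$ and $(9,9)$ for $i=2$. By Proposition \ref{prop: flat}, they are the weights of $\pi_0|_T$ up to a common shift.

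Lift $\gamma$ to an element of order five in the binary icosahedral group, and let $\zeta$ be its eigenvalue on the fiber of $\OO(1)$ at the fixed point. Choose bases of the fibers of $M_1,\dots,M_4$ in which $\gamma$ and $T$ are diagonal. Denote the weights of the diagonal torus of $\SL_3^4$ by $a_j,b_j$ for $j=-1,0,1$, and by $c_j,d_j$ for $j=1,2,3$. We number them as follows. The weights $a_j$ and $b_j$ take the value $\zeta^{j}$ on $\gamma$ if $i=1$, and $\zeta^{2j}$ if $i=2$. The three weights of $U_k$ take the values $\zeta^{k+2},\zeta^{k-2},\zeta^{-2k}$, in this order. Within one factor, a weight has norm $2/3$ and two different weights have inner product $-1/3$. Different factors are orthogonal.

Consider the following roots $\beta_1,\dots,\beta_4$ of $\g$, listed with their restrictions to $T$.
\[
\begin{array}{c|cccc}
i=1&a_0-b_0+d_1&a_0+b_1+c_2&-a_{-1}+c_2+d_1&-b_0+c_2-d_3\\
&(0,1)&(1,0)&(1,1)&(1,2)\\ \hline
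i=2&a_{-1}+b_1+c_1&a_{-1}-b_{-1}+d_1&-a_0+c_1+d_1&a_{-1}-c_3-d_3\\
&(1,0)&(0,1)&(1,1)&(2,2)
\end{array}
\]
Each of them is trivial on $\gamma$, and any two in one row have inner product $1$. So they generate the root system of one factor of $K$, and some projection $\pi$ has the weights $0,\beta_1,\dots,\beta_4$ up to a shift. After shifting by $(0,1)$ for $i=1$ and by $(1,1)$ for $i=2$, the weights of $\pi|_T$ become the lists in the statement. Their sums are $(3,9)$ and $(9,9)$.

The sum of the weights modulo $5$ is the homomorphism $\pi_1(T)\to\pi_1(K)\to\pi_1(\PGL_5)$. We have seen that it is nonzero and is the same for $\pi$ and $\pi_0$. By the last assertion of Proposition \ref{prop: flat}, $\pi=\pi_0$. Since the sums agree exactly, no further shift occurs.
\end{proof}

\begin{lem}\label{lem: fiber}
We have $\Phi(V^{(i)})\simeq\Lambda_i$ for $i=1,2$.
\end{lem}

\begin{proof}
For the grading by $\lambda$, the ring $R_i$ lives in nonnegative degrees and its part of degree zero is $\CC$. Since it is normal, it is a domain. The monodromy group of $R_i$ over $N_i$ is therefore transitive. It is generated by the local monodromies around $\Theta$, which are transpositions, so it is $S_6$. Consequently,
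\begin{equation}\label{eqn: primitive}
\text{every element of $R_i\setminus\CC[N_i]$ has degree six over $\CC(N_i)$.}
\end{equation}

The $\lambda$-degrees of the basis are $0,3,4,6,7,10$ for $i=1$ and $0,6,9,9,12,18$ for $i=2$. Both lists are symmetric. By a theorem of Stanley \cite[Theorem 4.4]{Sta}, a positively graded Cohen--Macaulay domain whose Hilbert series satisfies $H(1/q)=\pm q^eH(q)$ for some $e$ is Gorenstein. So $R_i$ is Gorenstein, and so is its fiber $\Lambda=\Phi(V^{(i)})$. The socle of $\Lambda$ is spanned by the basis element $s$ of highest degree, and multiplication pairs complementary degrees perfectly.

Let $i=2$, and name the basis of Lemma \ref{lem: basis} $x,y,z,e,s$, in the order given there. After rescaling, the only products in $\Lambda$ of two of these elements that can be nonzero are
\[
xe=s,\qquad yz=-s,\qquad x^2=\kappa e,
\]
with $\kappa\in\CC$. If $\kappa\ne0$, then $\Lambda\simeq\Lambda_2$. The ring $\CC[N_2]$ has no nonzero element of degree $(1,0)$, $(0,1)$ or $(-1,-1)$. So in $R_2$ the element $x^2-\kappa e$ is a combination of $1$ and $x$. By \eqref{eqn: primitive}, $\kappa\neq0$.

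Let $i=1$, and name the basis $y,e,x,f,s$, in the order given. After rescaling, the products that can be nonzero in $\Lambda$ are
\[
xe=yf=s,\qquad y^2=\kappa e,\qquad xy=\kappa' f .
\]
Associativity gives $\kappa=\kappa'$. If $\kappa\ne0$, then $\Lambda\simeq\Lambda_1$. Suppose that $\kappa=0$. The ring $\CC[N_1]$ has no nonzero element of degree $(0,1)$, $(-1,0)$ or $(-1,-1)$, and its part of degree $(-1,1)$ is spanned by a coordinate $t$. Hence there is $h\in\CC[N_1]$ such that $r=y^2-h$ is a constant multiple of $tx$ in $R_1$. By \eqref{eqn: primitive}, the elements
\[
1,\ y,\ r,\ yr,\ r^2,\ yr^2
\]
are linearly independent over $\CC[N_1]$. Their determinant with respect to the basis is thus nonzero. It has degree $(0,15)-(3,9)=(-3,6)$, and it is divisible by $t^6$. The quotient has degree $(3,0)$. But $\CC[N_1]$ has no nonzero element of that degree, a contradiction.
\end{proof}

\subsection*{Versality}
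We grade $\Lambda_1$ and $\Lambda_2$ as in the last proof.

\begin{lem}\label{lem: T1}
The base of the miniversal deformation of $\Lambda_i$ is smooth, and its coordinates have the same degrees as those of $N_i$.
\end{lem}

\begin{proof}
For $\Lambda_1$ we have $\deg x=(1,1)$ and $\deg y=(0,1)$. The miniversal deformation is
\[
x^2+t_1y^2+t_2y+t_3=0,\qquad y^3+t_4y+t_5+t_6xy+t_7x=0,
\]
and $t_1,\dots,t_7$ have the degrees listed in Lemma \ref{lem: cohomology}.

For $\Lambda_2=\CC[x,y,z]/I$, the variables have degrees $(1,1)$, $(2,1)$ and $(1,2)$. Finite Gorenstein subschemes of $\Aff^3$ are unobstructed and smoothable; see \cite{BE,CN}. So the base is smooth and $\dim\Hom(I,\Lambda_2)=18$. The exact sequence
\[
0\to\Der(\Lambda_2)\to\Lambda_2^{\oplus3}\to\Hom(I,\Lambda_2)\to T^1(\Lambda_2)\to0
\]
gives $\dim T^1(\Lambda_2)=\dim\Der(\Lambda_2)$. A derivation sends $x,y,z$ into the maximal ideal, which gives $15$ parameters. The relations $xy$ and $xz$ impose two linear conditions each, and the other three relations impose one each. These conditions are independent, so $\dim T^1(\Lambda_2)=8$.

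The Pfaffians of the skew $5\times5$ matrix $(m_{jk})$ with
\[
m_{12}=x^2,\qquad m_{34}=x,\qquad m_{14}=m_{25}=y,\qquad m_{15}=m_{23}=z,
\]
and with zeros elsewhere above the diagonal, are $(xy,xz,-y^2,z^2,x^3+yz)$. Adding a parameter to one entry changes them to first order as follows.
\[
\begin{array}{ccc@{\qquad\quad}ccc}
\toprule
\text{entry}&\text{change}&\text{degree}&\text{entry}&\text{change}&\text{degree}\\
\midrule
m_{12}&(0,0,0,0,x)&(2,2)&m_{34}&(y,z,0,0,x^2)&(1,1)\\
m_{24}&(0,0,z,0,0)&(3,0)&m_{13}&(0,0,0,-y,0)&(0,3)\\
m_{45}&(z,0,x^2,0,0)&(2,0)&m_{35}&(0,-y,0,x^2,0)&(0,2)\\
m_{14}&(0,0,-y,0,z)&(2,1)&m_{23}&(0,0,0,z,y)&(1,2)\\
\bottomrule
\end{array}
\]
The only trivial deformations in these degrees come from $\partial_x$, $\partial_y$ and $\partial_z$. They are $(y,z,0,0,3x^2)$, $(x,0,-2y,0,z)$ and $(0,x,0,2z,y)$. So the table gives eight nonzero classes of distinct degrees, and these form a basis of $T^1(\Lambda_2)$.
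\end{proof}

\begin{lem}\label{lem: versal}
The morphism $N_1\sqcup N_2\to\Cov_6$ given by $\R$ is smooth, and its image is $\Cov_6^\circ$.
\end{lem}

\begin{proof}
Write $N=N_i$. We first claim that a vector field $\xi$ on $N$ with $\xi(\delta)=0$ vanishes at $0$. The module $Q=(R^1p_*\V)^\Gamma$ is the cokernel of a square matrix with determinant $\delta\ne0$, so it has no embedded points. As $\delta$ is reduced, $Q$ is a line bundle on a dense open subset of $\Theta(\V)$. By Lemma \ref{lem: generic}, the Kodaira--Spencer class of $\xi$ in $Q$ vanishes at the general points of $\Theta(\V)$. So this class is zero. The Kodaira--Spencer map is injective at $0$, and the claim follows.

Now grade by $\lambda$ alone. The miniversal deformation of $\Lambda_i$ can be chosen $\Gm$-equivariant, and every equivariant formal deformation is induced from it by an equivariant map \cite[\S2]{Pin}. Let $\varphi_1,\dots,\varphi_m$ be the components of such a map for the family $R_i$. They are homogeneous, so they are polynomials. Since $\delta$ is the discriminant of $R_i$ up to a constant, it is a polynomial in the $\varphi_j$. By Lemma \ref{lem: T1}, after graded linear changes of coordinates we can write
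\[
\varphi_j=\epsilon_jt_j+\psi_j,\qquad\epsilon_j\in\{0,1\}.
\]
Here $t_1,\dots,t_m$ are coordinates on $N$, we have $\deg\varphi_j=\deg t_j$, and $\psi_j$ involves only coordinates of smaller degree.

Suppose that some $\epsilon_j$ is zero, and among these indices choose $l$ with $\deg t_l$ maximal. Replace $t_j$ by $\varphi_j$ whenever $\epsilon_j=1$. This is a triangular change of coordinates, and after it no $\varphi_j$ involves $t_l$. Then $\partial\delta/\partial t_l=0$, against the claim. So all $\epsilon_j$ are $1$, and $N\to\Cov_6$ is smooth at $0$. The locus where this morphism is smooth and lands in $\Cov_6^\circ$ is open and $\Gm$-stable, so it is all of $N$.

The image of $N_1\sqcup N_2$ is open, so it is stable under generization. By the classification in \cite{CN,Poo}, the local Gorenstein algebras of length at most six and embedding dimension at most three are
\begin{gather*}
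\CC[x]/(x^k)\ \ (k\le6),\qquad\CC[x,y]/(xy,x^2-y^k)\ \ (k=2,3,4),\qquad\CC[x,y]/(xy,x^3-y^3),\\
\Lambda_1,\qquad\Lambda_2,\qquad\Lambda_3=\CC[x,y,z]/(xy,xz,y^2,z^2,x^2+yz).
\end{gather*}
For $\varepsilon\ne0$, the ideals $(x^2-\varepsilon y,y^3)$, $(x^2-\varepsilon y^2,y^3)$ and $(x^2,y^3-\varepsilon xy)$ deform $\Lambda_1$ to
\[
\CC[x]/(x^6),\qquad\CC[x,y]/(xy,x^3-y^3),\qquad\CC[x,y]/(xy,x^2-y^4).
\]
The first of these deforms to every product of algebras $\CC[x]/(x^k)$ of total length six. The last deforms to $\CC[x,y]/(xy,x^2-y^2q(y))$ with $q$ monic and quadratic, and this gives all products with a factor $\CC[x,y]/(xy,x^2-y^k)$. Finally, replacing $x^3$ by $x^3+\varepsilon x^2$ deforms $\Lambda_2$ to $\Lambda_3\times\CC$. These are all the points of $\Cov_6^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The assertion on the discriminant is part of Proposition \ref{prop: flat}. Put $N=N_1\sqcup N_2$ and $\mathfrak X=\BB\times_{\Cov_6}N$. By Lemma \ref{lem: versal} and descent, it is enough to prove that the projection $q\colon\mathfrak X\to N$ is an isomorphism. The family on $N$ gives a section $s$ of $q$. We show that $s\circ q$ is isomorphic to the identity.

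Let $Z\to\mathfrak X$ be a smooth morphism from a scheme of finite type. The composition $Z\to\BB$ is smooth by Lemma \ref{lem: versal}. So $Z$ is smooth, and it carries an icosahedral bundle $\V$ for which $\Theta(\V)$ is a reduced divisor. It also carries the bundle $\V'$ pulled back from $N$, together with an isomorphism $\Phi(\V)\simeq\Phi(\V')$. Comparing discriminants gives $\Theta(\V)=\Theta(\V')$.

Over $BS$, the morphism $\Phi$ is the usual equivalence between $S_6$-torsors and \'etale covers of degree six. So away from $\Theta(\V)$ the isomorphism of covers comes from a unique isomorphism $\V\simeq\V'$. By Lemma \ref{lem: rigidity} it extends uniquely to $Z$, and by density the extension induces the given isomorphism of covers. By uniqueness, these isomorphisms are compatible as $Z$ varies. They define the required isomorphism between $s\circ q$ and the identity.

Hence $\Phi$ is an isomorphism over $\Cov_6^\circ$, and $\Phi^{-1}(\Cov_6^\circ)$ is the image of $N$ in $\BB$. The image of $N_i$ is open and contains $V^{(i)}$, and each of its points specializes to $V^{(i)}$ under $\lambda$. So it is the set of generizations of $V^{(i)}$.
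\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: twin}]
Compose the inverse of $\Phi$ on $\Cov_6^\circ$ with the morphism $\BB\to\Cov_6$ given by the algebra $\R'$ of Proposition \ref{prop: flat}.
\end{proof}

\begin{rmk}\label{rmk: Q}
The isomorphism of Theorem \ref{thm: main} descends to $\QQ$, so it holds over every base of characteristic zero. Indeed, $[Y/\Gamma]$ is the root stack of $\PP^1$ with orders $2$, $3$ and $5$ at $0$, $1$ and $\infty$, which is defined over $\QQ$. Bundles on it for the split group of type $E_8$, with adjoint bundle of Euler characteristic zero, give a model of $\BB$ and of $\Theta$ over $\QQ$. Over $\overline\QQ$, the complement $BS$ of $\Theta$ has only one connected \'etale cover of degree six whose monodromy around $\Theta$ is a transposition, and this cover has no nontrivial automorphism. By Galois descent it is defined over $\QQ$, and so is the integral closure $\R$. Local freeness of $\R$, and the property that $\Phi$ is an isomorphism over $\Cov_6^\circ$, can both be checked over $\CC$.
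\end{rmk}

\end{document}
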